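# Nonlinear superposition of BGK waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The one-dimensional Vlasov–Poisson system has undamped travelling waves (BGK waves) close to every homogeneous equilibrium. Formal and numerical work has long suggested that several such waves, moving at different speeds, can coexist for all time. We prove that they can. For any number of waves, any wave numbers and almost any speeds, we construct exact quasi-periodic solutions arbitrarily close to a given equilibrium in $W^{s,p}$, $s<1+1/p$. For $p=2$ this range cannot be extended beyond $s=3/2$. The proof rests on a multiscale control of the self-energy of the electric field.*

## 1. Introduction

A collisionless electron gas on a neutralizing background is described, in one periodic dimension, by

$$\partial_tf+v\,\partial_xf-\partial_x\phi\,\partial_vf=0,\qquad -\partial_x^2\phi=\rho-\bar\rho,\qquad \rho=\int f\,dv. \tag{1.1}$$

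Here $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, $v\in\mathbb R$, and $\bar\rho$ is the mean of $\rho$. Every function $f_0(v)$ is an equilibrium. There are also the travelling waves of Bernstein, Greene and Kruskal [BGK], for which $f$ is a function of the particle energy in the frame of the wave.

Buchanan and Dorning [BD1, BD2] proposed that small waves with different speeds can be superposed, and they constructed approximate solutions of this kind. The obstacle to an exact solution is that two waves already destroy the conservation of the particle energy. The particle motion then has a dense set of resonances, and $f$ must be invariant under this motion while producing the field that drives it. As far as we know, the existence of such states near a smooth equilibrium has remained open. Earlier results are discussed in Appendix A1.

Fix positive integers $k_1,\dots,k_n$ and real speeds $c_1,\dots,c_n$, and set $\mathbf k=(k_i)$, $\boldsymbol\omega=(k_ic_i)$. We look for solutions of the form

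$$f=\mathsf f(\theta,v),\qquad \phi=\Phi(\theta),\qquad \theta_i=k_i(x-c_it),\qquad \theta\in\mathbb T^n. \tag{1.2}$$

We assume that, for some $\gamma,\tau>0$,

$$|\boldsymbol\omega\cdot\nu|\ge\gamma|\nu|^{-\tau}\qquad\text{for all }\nu\in\mathbb Z^n\setminus\{0\}\text{ with }\mathbf k\cdot\nu=0. \tag{1.3}$$

Given $1<p<\infty$ and $0\le s<1+1/p$, we write

$$\|f\|_*=\|f\|_{W^{s,p}(\mathbb T\times\mathbb R)}+\|(1+v^2)f\|_{L^1(\mathbb T\times\mathbb R)}.$$

**Theorem 1.** *Let $f_0=f_0(v)\ge0$ satisfy $\|f_0\|_*<\infty$, and assume (1.3). Fix non-zero real numbers $a_1,\dots,a_n$, an integer $r_0\ge2$ and $\delta>0$. For every sufficiently small $\varepsilon>0$ there is a solution of (1.1) of the form (1.2) with the following properties.*

*(i) The function $\mathsf f$ is non-negative, has compact support, and belongs to $W^{1,q}$ for every $q<\infty$. The Vlasov equation holds almost everywhere and the Poisson equation holds classically.*

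*(ii) One has $\sup_{t\in\mathbb R}\|f(t)-f_0\|_*<\delta$.*

*(iii) One has $\Phi=\varepsilon\sum_{i=1}^na_i\cos\theta_i+o(\varepsilon)$ in $C^{r_0}(\mathbb T^n)$ as $\varepsilon\to0$.*

*Remarks.* (1) For $n=2$ condition (1.3) only says that $c_1\ne c_2$. The choice $k_1=k_2$, $c_1=-c_2$, $a_1=a_2$ gives time-periodic solutions whose field is a standing wave to leading order. For $n\ge3$ the condition holds for almost all speeds. If the components of $\boldsymbol\omega$ are rationally independent, the solution has $n$ independent time frequencies.

(2) The case $n=1$ is due to Lin and Zeng [LZ]. They also proved that, near a Penrose-stable equilibrium, a solution which stays close in $H^s$ for all time, with $s>3/2$, has zero field. So for $p=2$ the range of $s$ is optimal up to the endpoint.

(3) No stability assumption is made on $f_0$, and Maxwellians are included. Other spatial periods follow by scaling. If $f_0\neq0$, the symmetry $f\mapsto\mu f(\mu t,x,v/\mu)$ makes $\bar\rho$ exactly equal to $\int f_0\,dv$, at the price of multiplying the speeds by a factor $\mu$ close to $1$.

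*Our approach has a parallel in the work of Gentile and Gallavotti [GG] on elliptic lower-dimensional tori. There one absorbs the self-energy into the propagator, follows the singularities of the new propagator scale by scale using smooth cut-offs, and uses cancellations at the singularities forced by symmetry. In [GG] the remaining singularities are avoided by discarding values of the coupling. Here the cut-offs become part of the distribution function, which is adjusted on each scale so that no new singularity appears.*

We perform the resummations on operators instead of trees, and obtain convergence by a Newton iteration.

Section 2 reformulates the problem. Section 3 performs the first resummation and explains the strategy. Section 4 constructs the velocity profile. Section 5 estimates the self-energy at non-zero amplitude, and Section 6 proves the cancellations and completes the proof. Two technical steps are placed in Appendices A2 and A3.

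## 2. Contour formalism

By approximation we may assume that $f_0\in C_c^\infty$, and then that $s>1$. On $\mathbb T^n$ let

$$D=\mathbf k\cdot\partial_\theta,\qquad X=\boldsymbol\omega\cdot\partial_\theta,\qquad \mathcal D=\alpha D-X\quad(\alpha\in\mathbb R),$$

so that $\partial_x=D$ and $\partial_t=-X$. We write $\langle a\rangle$ for the average over $\mathbb T^n$ and $(a,b)=\langle ab\rangle$.

Set $k(\nu)=\mathbf k\cdot\nu$. Let $P$ be the projection on the Fourier modes with $k(\nu)\ne0$, and let $P_0=1-P$. A function $w$ with $Pw=0$ depends only on time and will be called *uniform*. When $k(\nu)\neq0$ we call

$$c(\nu)=\boldsymbol\omega\cdot\nu/k(\nu)$$

a *resonant velocity*. In particular $c(e_i)=c_i$.

We describe $f$ through its level curves, labelled by the mean velocity $\alpha$ of the particles lying on them. The data are:

- a compact interval $I$ and a closed set $\mathcal K\subset I$;
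- a function $m(\alpha)$ vanishing outside $\mathcal K$;
- smooth functions $\varphi_1,\dots,\varphi_n$ of $\alpha$, with $\int m=\int\varphi_jm=0$.

They will be chosen in Section 4. For $\lambda\in\mathbb R^n$ put

$$m_\lambda=\Big(1+\sum_j\lambda_j\varphi_j\Big)m,\qquad F_\lambda(v)=\int_{-\infty}^vm_\lambda\,d\alpha,\qquad F=F_\lambda|_{\lambda=0}.$$

The unknown is $z=(u,g,\lambda)$, where $u(\alpha,\theta)$ and $g(\theta)$ are odd in $\theta$, and $Pg=g$. Define

$$\Psi=\mathrm{id}+\varepsilon\mathbf k u,\qquad \ell=1+\varepsilon Du,\qquad Qa=a\circ\Psi,\qquad T=\ell Q,$$

$$W=Q^{-1}\mathcal Du,\qquad V=\alpha+\varepsilon W.$$

Since $\ell$ is the Jacobian of $\Psi$, the chain rule and duality give

$$DQ=TD,\quad Q^*=T^{-1},\quad P_0T=P_0,\quad \mathcal DQ=Q(VD-X),\quad \mathcal DTa=T\big(D(Va)-Xa\big). \tag{2.1}$$

Multiplication by a uniform function commutes with $D$, $P$, $Q$ and $T$.

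The equations to be solved are $\mathcal F(z)=(\mathcal F_1,\mathcal F_2)=0$, where

$$\mathcal F_1=\mathcal D^2u+Qg\quad(\alpha\in\mathcal K),\qquad \mathcal F_2=g-D^{-1}P\int W\,m_\lambda\,d\alpha. \tag{2.2}$$

Both expressions are odd in $\theta$. By (2.1),

$$\mathcal F_1=QB,\qquad B=(VD-X)W+g,\qquad P_0B=-XP_0W. \tag{2.3}$$

**Lemma 1.** *Assume that $m\in W^{s-1,p}$ and $m\in L^q$ for all $q<\infty$. Suppose that, for all small $\varepsilon$, we have a zero of $\mathcal F$, with $W$ bounded in $C^2(I\times\mathbb T^n)$ and $\lambda\to0$ as $\varepsilon\to0$. Extend $W$ to all real $\alpha$, with support in a fixed compact set and the same bound up to a constant. Let $\Lambda(\theta,\cdot)$ be the inverse of $\alpha\mapsto V(\alpha,\theta)$. Then*

$$\mathsf f=F_\lambda\circ\Lambda,\qquad \Phi=\varepsilon D^{-1}g$$

*solve (1.1), and $\sup_t\|f(t)-F\|_*\to0$ as $\varepsilon\to0$.*

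*Proof.* At $v=V(\alpha,\theta)$ the left side of the Vlasov equation equals $-\varepsilon\,m_\lambda(\alpha)\,\partial_v\Lambda\,B$. This vanishes, because $B=0$ on $\mathcal K$ and $m_\lambda=0$ elsewhere.

An integration by parts gives $\rho=-\int Vm_\lambda\,d\alpha$. By (2.3) and (1.3), $P_0W$ is independent of $\theta$ for $\alpha\in\mathcal K$. Hence

$$\rho-\bar\rho=-\varepsilon P\int Wm_\lambda\,d\alpha=-D^2\Phi.$$

Finally, $\Lambda-v=O(\varepsilon)$ in $C^2$. Composition with such maps is uniformly bounded on $W^{s,p}$, since $s<2$, and it converges to the identity on smooth functions. The last assertion follows by density. ∎

## 3. The first resummation

At $\varepsilon=0$ the equations (2.2) are linear. Eliminating $u$ gives

$$\Delta(\nu)\,g_\nu=0,\qquad \Delta(\nu)=1-\frac{h(c(\nu))}{k(\nu)^2},\qquad h(c)=h[m](c)=\mathrm{p.v.}\!\int\frac{m(\alpha)}{\alpha-c}\,d\alpha. \tag{3.1}$$

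The function $h$ is the self-energy of the field. Summing all its insertions replaces the bare propagator $k(\nu)^{-2}$ of the potential by $(k(\nu)^2-h(c(\nu)))^{-1}$.

If $h(c_i)=k_i^2$ for all $i$, we obtain a solution $z_0=(u_0,g_0,0)$ at $\varepsilon=0$, with

$$g_0=\sum_ib_i\sin\theta_i,\qquad b_i=-k_ia_i,\qquad u_0=-\mathcal D^{-2}g_0. \tag{3.2}$$

The rest of this section is motivation and is not used in the proofs.

To continue $z_0$ we must divide by $\alpha-c(\nu)$ for $\alpha\in\mathcal K$. Thus $m$ must vanish in a gap around each resonant velocity, and for $n\ge2$ these velocities are dense. We must also divide by $\Delta(\nu)$. Opening a gap changes $h$ nearby by an amount that is not small, however narrow the gap is. Each scale can therefore create new zeros of $k^2-h$, which later resonant velocities may approach. We prevent this by adding a counterterm to $m$ whenever a gap is opened.

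Some singularities cannot be removed. For $\delta_1>0$ let

$$Z=\{\nu:\ k(\nu)=0,\ |\boldsymbol\omega\cdot\nu|<\delta_1\},\qquad \mathcal S=\bigcup_{i,\pm}(\pm e_i+Z).$$

For $n\ge3$ the numbers $\Delta(\nu)$ with $\nu\in\mathcal S$ accumulate at zero. They correspond to slow modulations of the $n$ waves, and they will be handled by cancellations.

## 4. Multiscale construction of the profile

**Lemma 2.** *One can choose $I,\mathcal K,m,\varphi_j$, with $m\in W^{s-1,p}$ and $m\in L^q$ for all $q<\infty$, so that the following holds.*

*(i) There are $\gamma_1,\tau_1>0$ such that $|\alpha-c(\nu)|\ge\gamma_1|\nu|^{-\tau_1}$ whenever $\alpha\in\mathcal K$ and $k(\nu)\ne0$.*

*(ii) The numbers $h(c(\nu))$ are bounded, $h(c_i)=k_i^2$ and $h'(c_i)\neq0$. For every $\delta_1>0$, $|\Delta(\nu)|$ is bounded away from zero for $\nu\notin\mathcal S$.*

*(iii) One has $\int m=\int\varphi_jm=0$ and $h[\varphi_jm](c_i)=\delta_{ij}$.*

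*(iv) One has $\|F-f_0\|_*<\delta$, and $F_\lambda\ge0$ for small $|\lambda|$.*

*Moreover, uniformly in $\nu$,*

$$\Big|\int\frac{A(\alpha)\,m(\alpha)}{\alpha-c(\nu)}\,d\alpha\Big|\le C\|A\|_{H^1(I)}. \tag{4.1}$$

*Proof.* We first note that (4.1) follows from the boundedness of $h(c(\nu))$. Let $c'$ be the point of $I$ nearest to $c(\nu)$, and subtract $A(c')$ from $A$. The integral is then at most

$$|A(c')|\,|h(c(\nu))|+\|A'\|_{L^2}\int|m|\,|\alpha-c'|^{-1/2}\,d\alpha.$$

So the constant in (4.1) depends only on $I$, $\sup_\nu|h(c(\nu))|$ and $\|m\|_{L^3}$.

*Scale zero.* In Appendix A2 we construct an interval $I$ and a Lipschitz function $m_0$, supported in $I$ and with zero integral. Its primitive $F^0$ and the function $h_0=h[m_0]$ satisfy:

- (a) $\|F^0-f_0\|_*<\delta$, and $F^0(v)\ge\mathrm{const}\cdot\operatorname{dist}(v,\partial I)^2$ on $I$, with a positive constant;
- (b) $\operatorname{dist}(c(\nu),\partial I)\ge\gamma'|\nu|^{-n-1}$ for some $\gamma'>0$;
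- (c) $|h_0|\le1/4$ outside $I$;
- (d) $h_0(c_i)=k_i^2$, and on disjoint intervals $J_i=(c_i-\delta_0,c_i+\delta_0)\subset I$ one has $m_0=0$, $|h_0-k_i^2|\le1/4$ and $\inf|h_0'|>0$.

Let $G_0=(\mathbb R\setminus I)\cup\bigcup_iJ_i$.

*The scales.* For $j\geq1$ set $N_{j+1}=N_j^{16}$ and $d_j=N_j^{-E}$. Let $\mathcal R_j$ be the set of resonant velocities $c(\nu)\in I$ with $|\nu|\le N_j$. We have

$$c(\nu)-c(\nu')=\frac{\boldsymbol\omega\cdot\big(k(\nu')\nu-k(\nu)\nu'\big)}{k(\nu)k(\nu')}.$$

The integer vector in the numerator is orthogonal to $\mathbf k$, so (1.3) applies to it. Together with (b), this lets us fix $E$ so that, for all large $N_1$, distinct points of $\mathcal R_j\cup\partial I$ are at least $2d_j$ apart and

$$\#\mathcal R_j\le d_j^{-\vartheta},\qquad \vartheta=\min\{1/100,\ 1+1/p-s\}.$$

Until the last step, constants are independent of $j$ and $N_1$, and $N_1$ is taken large.

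Choose a smooth even function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Choose a smooth odd function $\psi$, supported in $\{1\le|y|\le2\}$, with $\int\psi(y)\,dy/y=1$.

Suppose that $m_{j-1}$ has been defined and vanishes on an open set $G_{j-1}$. Write $h_{j-1}=h[m_{j-1}]$. Call $c\in\mathcal R_j$ *near* if $\operatorname{dist}(c,G_{j-1})\le d_j$, and *far* otherwise. Set $\beta_c=0$ for near points and $\beta_c=h_{j-1}(c)$ for far points. Define

$$\mu_c(\alpha)=m_{j-1}(\alpha)\,\chi\Big(\frac{\alpha-c}{d_j^3}\Big)+\beta_c\,\psi\Big(\frac{\alpha-c}{d_j^3}\Big),$$

$$m_j=m_{j-1}-\sum_{c\in\mathcal R_j}\mu_c,\qquad G_j=G_{j-1}\cup\bigcup_{c\in\mathcal R_j}(c-d_j^4,\,c+d_j^4). \tag{4.2}$$

The functions $\mu_c$ have disjoint supports in $I$, and $m_j$ vanishes on $G_j$.

*Inductive bounds.* Put $M_j=1+\sup|m_j|+\sup|h_j|$ and $d_0=d_1^{1/16}$. We claim that

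$$M_j\le C^{j+1},\qquad \operatorname{Lip}m_j\le d_j^{-4}. \tag{4.3}$$

In particular $M_{j-1}$ is smaller than any fixed negative power of $d_j$, and $\operatorname{Lip}m_{j-1}\le d_j^{-1/4}$.

We use two elementary facts. If $\mu$ is Lipschitz and supported in an interval of length $l$, then $\sup|h[\mu]|\le Cl\operatorname{Lip}\mu$. If $\mu$ is Lipschitz and supported in $I$, then $h[\mu]$ is $\frac12$-Hölder with constant $C\operatorname{Lip}\mu$.

Assume (4.3) for $j-1$. Then $|\mu_c|\le CM_{j-1}$ and $\operatorname{Lip}\mu_c\le CM_{j-1}d_j^{-3}$. Hence

$$|h[\mu_c]|\le CM_{j-1}\ \text{ everywhere},\qquad |h[\mu_c](y)|\le CM_{j-1}d_j^2\ \text{ if }|y-c|\ge d_j. \tag{4.4}$$

A given $y$ satisfies $|y-c|<d_j$ for at most one $c\in\mathcal R_j$. The other points contribute at most $d_j$ in total. This proves (4.3) for $j$.

*The self-energy in the gaps.* If $c$ is near, then $|m_{j-1}|\le2d_j^{3/4}$ on the support of $\mu_c$. Therefore $\sup|h[\mu_c]|\le Cd_j^{3/4}$. There are now three cases for $y\in G_j$.

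1. If $y\in G_{j-1}$, every far point is at distance more than $d_j$ from $y$. Hence $|h_j(y)-h_{j-1}(y)|\le Cd_j^{3/4}$.

2. If $|y-c|<d_j^4$ with $c$ near, the same bound holds. There is also $y'\in G_{j-1}$ with $|y-y'|\le2d_j$, and the Hölder bound gives $|h_j(y)-h_{j-1}(y')|\le Cd_j^{1/4}$.

3. If $|y-c|<d_j^4$ with $c$ far, replace $m_{j-1}(\alpha)$ by $m_{j-1}(c)$ in $\mu_c$. This changes $h[\mu_c]$ by at most $Cd_j^3\operatorname{Lip}m_{j-1}$. Since $h[\chi](0)=0$ and $h[\psi](0)=1$, we get $h[\mu_c](y)=h_{j-1}(c)+O(M_{j-1}d_j)$. Hence $|h_j(y)|\le d_j^{1/2}$.

Let $\eta_j=\sum_{1\le i\le j}d_i^{1/5}$. By induction, every $y\in G_j$ satisfies

$$|h_j(y)|\le\eta_j,\qquad\text{or}\qquad |y-y_0|+|h_j(y)-h_0(y_0)|\le\eta_j\ \text{ for some }y_0\in G_0. \tag{4.5}$$

*The limit.* The bounds on $\mu_c$ give

$$\|m_j-m_{j-1}\|_{W^{s-1,p}}\le CM_{j-1}d_j^{\,2(1+1/p-s)},\qquad \|m_j-m_{j-1}\|_{L^q}\le CM_{j-1}d_j^{2/q},$$

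and also $\|m_j-m_{j-1}\|_{L^1}\le d_j^{5/2}$. So $m_j$ converges in all these spaces to a function $\bar m$, and $\bar m\to m_0$ as $N_1\to\infty$.

The limit vanishes outside $\mathcal K=\mathbb R\setminus\bigcup_jG_j$. Property (i) follows from (4.2) and (b), because the first $N_j\ge|\nu|$ is at most $\max\{N_1,|\nu|^{16}\}$. Every $c(\nu)$ lies in some $G_j$, so $h_j(c(\nu))\to h[\bar m](c(\nu))$. By (4.5), inequality (4.1) holds for $\bar m$ with a constant independent of $N_1$.

The $n+1$ functionals $\varphi\mapsto\int\varphi m_0$ and $\varphi\mapsto h[\varphi m_0](c_i)$ are linearly independent, since a non-zero rational function has finitely many zeros. Choose smooth functions $\bar\varphi_0,\dots,\bar\varphi_n$ dual to them. There are then numbers $t_j=O(\|\bar m-m_0\|_{L^1})$ such that

$$m=\Big(1+\sum_jt_j\bar\varphi_j\Big)\bar m$$

satisfies $\int m=0$ and $h(c_i)=k_i^2$. By (4.1), this correction changes the numbers $h(c(\nu))$ by an amount that tends to zero as $N_1\to\infty$, uniformly in $\nu$.

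We check (ii). By (4.5), (c) and (d), for each $\nu$ one of two things happens. Either $|h(c(\nu))|\le1/2$, in which case $\Delta(\nu)\ge1/2$. Or $c(\nu)$ and $h(c(\nu))$ are close to $y_0$ and $h_0(y_0)$, for some $y_0$ in some $J_i$. In the second case $|h(c(\nu))-k_i^2|\le1/2$, so $\Delta(\nu)$ can be small only if $k(\nu)=\pm k_i$.

Suppose then that $k(\nu)=\pm k_i$. If $|c(\nu)-c_i|\ge\delta_0/2$, then (d) bounds $|\Delta(\nu)|$ from below. On $\{|c-c_i|\le\delta_0/2\}$ the function $h$ is $C^1$-close to $h_0$, because $m-m_0$ is small in $L^1$ and vanishes on $J_i$. There $h'\ne0$ and $|\Delta(\nu)|\ge\mathrm{const}\,|c(\nu)-c_i|$. Writing $\nu=\pm(e_i+\nu')$, we have $k(\nu')=0$ and $c(\nu)-c_i=\boldsymbol\omega\cdot\nu'/k_i$. This proves (ii).

The change made on scale $j$ is supported at distance at least $d_j$ from $\partial I$. Therefore, for all $t>0$,

$$\int_{\operatorname{dist}(\alpha,\partial I)\le t}|m-m_0|\,d\alpha\le o(1)\,t^2\qquad(N_1\to\infty).$$

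Now fix $N_1$. By (a), $F$ is bounded below by a positive multiple of $\operatorname{dist}(v,\partial I)^2$ on $I$, and $\|F-f_0\|_*<\delta$. Linear independence gives functions $\varphi_j$ satisfying (iii). They change $F$ by $O(|\lambda|)\operatorname{dist}(v,\partial I)^2$, which proves (iv). ∎

The profile is now fixed. All constants below may depend on it.

## 5. The self-energy at non-zero amplitude

**Norms.** For functions of $\theta$, $\|\cdot\|_r$ is the norm of $H^r(\mathbb T^n)$. For functions on $\mathcal K\times\mathbb T^n$ we set

$$\|u\|_r^2=\sum_\nu(1+|\nu|)^{2r}|u_\nu|_{\mathcal K}^2,$$

where $|a|_{\mathcal K}$ is the least $H^3(I)$ norm of an extension of $a$. The extension of least norm is linear in $a$. It therefore extends $u$ to $I\times\mathbb T^n$ simultaneously for all $r$, and we use it to define $\Psi,Q,T,W$ for every $\alpha\in I$.

Let $\|z\|_r=\|u\|_r+\|g\|_r+|\lambda|$ and $[z]_r=1+\|z\|_r$.

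By (1.3) and Lemma 2(i), the operator $\mathcal D^{-1}$ loses a fixed number of derivatives on functions of zero mean. Indeed, on $\mathcal K$ its multiplier agrees with a function of $\alpha$ whose $C^3$ norm is polynomial in $|\nu|$. The operator $X^{-1}$ likewise loses a fixed number of derivatives on uniform functions of zero mean.

We use the standard tame estimates for products, compositions and inverses of maps near the identity; see [Ha]. In particular, at fixed $\alpha$ and for integer $r\geq0$,

$$\|a\,(y\circ\Psi^{\pm1})\|_r\le C|a|_{C^0}\|y\|_r+C\big(|a|_{C^r}+|a|_{C^0}|u|_{C^{r+1}}\big)\|y\|_0. \tag{5.1}$$

The symbol $\sigma_1$ denotes a loss of derivatives that depends only on $n,\tau,\tau_1$ and is enlarged finitely many times. We then fix an integer $\sigma\ge10\sigma_1+r_0+n+5$. We work with trigonometric polynomials $z$ in the ball

$$\|z-z_0\|_\sigma\le\varrho,\qquad \eta=\varepsilon+\varrho\ll1,$$

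and only with integer indices $r\le200\sigma$. Constants do not depend on $\varepsilon$, $\varrho$ or $z$.

**Definition 1.** *A linear operator $K$ is called small if*

$$\|Ky\|_0\le C\eta\|y\|_0,\qquad \|Ky\|_r\le C\eta\|y\|_r+C[z]_{r+\sigma_1}\|y\|_0. \tag{5.2}$$

Sums and products of small operators are small. So is the product of a small operator with one that is bounded on every $H^r$.

**The linearized equations.** We seek an approximate solution $\hat z=(\hat u,\hat g,\hat\lambda)$ of $d\mathcal F(z)\hat z=-\mathcal F(z)$. As in the Lagrangian proof of the KAM theorem [SZ, LM], put $\hat u=\ell\beta$ and $\mathsf p=\ell^2\mathcal D\beta$.

Differentiating $QW=\mathcal Du$ shows that the variation of $W$ is $T^{-1}\mathsf p$. The identity $\varepsilon D\mathcal F_1=\mathcal D^2\ell+\varepsilon\ell\,QDg$ gives

$$\ell\;d\mathcal F_1\hat z=\mathcal D\mathsf p+T\hat g+\varepsilon\hat u\,D\mathcal F_1. \tag{5.3}$$

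We drop the last term, which is quadratically small, and define

$$\mathsf p=\mathsf p_0-\mathcal D^{-1}(T\hat g+\ell\mathcal F_1),\qquad \hat u=\ell\,\mathcal D^{-1}(\ell^{-2}\mathsf p). \tag{5.4}$$

The function $T\hat g+\ell\mathcal F_1$ has zero mean because it is odd. The constant $\mathsf p_0(\alpha)$ is fixed by $\langle\ell^{-2}\mathsf p\rangle=0$.

On the range of $P$ introduce

$$S=PQD^{-1},\qquad H=\mathcal D^{-1}D.$$

The operator $H$ is symmetric, with multiplier $(\alpha-c(\nu))^{-1}$. By (2.1), $DS=T$ and $S^*=-D^{-1}PT^{-1}P$. Substituting (5.4) in the second linearized equation yields

$$(\mathcal A+\mathcal A_1)\hat g+\sum_j\hat\lambda_jY_j=\mathsf r, \tag{5.5}$$

where

$$\mathcal A=1-\int S^*HS\,m_\lambda\,d\alpha,\qquad Y_j=-D^{-1}P\int W\varphi_jm\,d\alpha,$$

$$\mathcal A_1\hat g=\int(A_1,\hat g)\,A_2\,m_\lambda\,d\alpha,\qquad A_1=\frac{S^*HP\ell^{-2}}{\langle\ell^{-2}\rangle},\qquad A_2=-D^{-1}PT^{-1}1.$$

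The right side is $\mathsf r=-\mathcal F_2+D^{-1}P\int T^{-1}\mathsf p_1\,m_\lambda\,d\alpha$, where $\mathsf p_1$ is the value of $\mathsf p$ for $\hat g=0$. It is odd, and it is a tame linear function of $\mathcal F(z)$. The functions $A_1,A_2$ are $O(\varepsilon)$.

At $\varepsilon=0$, $\lambda=0$, the operator $\mathcal A$ has multiplier $\Delta(\nu)$. For each fixed $\alpha$ the operator $H$ loses derivatives, but the next lemma shows that the integral over $\alpha$ does not.

**Lemma 3.** *Let $K=K^0+K^1$ be a family of operators with values in the range of $P$, strongly $C^1$ in $\alpha\in I$. Suppose that, uniformly in $\alpha$, the operators $K^0,\partial_\alpha K^0$ and their adjoints are bounded on every $H^r$, while $K^1,\partial_\alpha K^1$ and their adjoints are small. Then*

$$\int K^*HK\,m_\lambda\,d\alpha-\int K^{0*}HK^0\,m\,d\alpha$$

*is small.*

*Proof.* Since $H^1(I)$ is an algebra, (4.1) gives

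$$\Big|\int\frac{ab\,m_\lambda}{\alpha-c(\nu)}\,d\alpha\Big|\le C\|a\|_{H^1}\|b\|_{H^1}.$$

By the Riesz representation theorem this integral equals $\int(b\,L_\nu a+\partial_\alpha b\,L'_\nu a)\,d\alpha$. The operators $L_\nu,L'_\nu:H^1(I)\to L^2(I)$ are bounded uniformly in $\nu$, and they change by $O(|\lambda|)$ when $m$ is replaced by $m_\lambda$.

Acting mode by mode, they define bounded operators $L,L':H^1(I;H^r)\to L^2(I;H^r)$ for all $r$. We have

$$\int K^*HK\,m_\lambda\,d\alpha=\int\big(K^*LK+(\partial_\alpha K)^*L'K\big)\,d\alpha.$$

After expanding, each term of the difference contains a small factor or a factor $O(|\lambda|)$. ∎

The family $K=S$, with $K^0=D^{-1}$, satisfies these hypotheses. Indeed, if $Q_t$ denotes composition with $\mathrm{id}+t\varepsilon\mathbf ku$, then

$$S-D^{-1}=\varepsilon\int_0^1P\,u\,Q_t\,dt,\qquad \partial_\alpha S=\varepsilon P\,(\partial_\alpha u)\,Q. \tag{5.6}$$

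Estimate (5.1) applies to these operators and to their adjoints.

## 6. Cancellations and the infrared problem

It remains to deal with the modes in $\mathcal S$. In [GG, Lemma 2] the self-energy matrix vanishes to second order at zero frequency in the phase directions, and to first order in the mixed entries. We prove an operator version of this property. Put

$$\gamma_i=b_i^{-1}\partial_{\theta_i}g,\qquad \zeta_i=b_i^{-1}PT\partial_{\theta_i}W.$$

The function $\gamma_i$ is even and close to $\cos\theta_i$, and $\zeta_i$ is odd. For uniform functions $w_i,\xi_i$, and for $y$ in the range of $P$, define

$$J(w,y)=\sum_iw_i\gamma_i+y,\qquad R(\xi,y)=Sy-\sum_i\xi_iD^{-1}\zeta_i.$$

**Lemma 4.** *One has*

$$\big(J(w',y'),\mathcal AJ(w,y)\big)=(y',y)-\int\big(R(Xw',y'),HR(Xw,y)\big)m_\lambda\,d\alpha+\mathcal E, \tag{6.1}$$

*with $|\mathcal E|\le C\|\mathcal F(z)\|_{\sigma}\,\|(w,y)\|_{\sigma_1}\|(w',y')\|_0$.*

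Thus, up to the error, the phase modulations $w,w'$ enter only through $Xw,Xw'$.

*Proof.* Write $\simeq$ for equality up to terms that are linear in $\mathcal F(z)$, with a fixed loss of derivatives. All identities are used only for $\alpha\in\mathcal K$.

By (2.3) and (1.3), $B\simeq0$ and $P_0\partial_{\theta_i}W\simeq0$. Differentiate $B$ and $\mathcal F_2$ with respect to $\theta_i$ and use (2.1). This gives

$$\mathcal D\zeta_i\simeq-T\gamma_i,\qquad \int S^*\zeta_i\,m_\lambda\,d\alpha\simeq-\gamma_i. \tag{6.2}$$

If $w_i$ is uniform, then $w_i\mathcal D\zeta_i=\mathcal D(w_i\zeta_i)+(Xw_i)\zeta_i$. Since $HS=\mathcal D^{-1}T$, the first relation in (6.2) implies

$$HS\sum_iw_i\gamma_i\simeq-\sum_iw_i\zeta_i-H\Xi,\qquad \Xi=\sum_i(Xw_i)D^{-1}\zeta_i. \tag{6.3}$$

Write $R=R(Xw,y)=Sy-\Xi$. By (6.3) and the second relation in (6.2),

$$\mathcal AJ(w,y)\simeq y-\int S^*HR\,m_\lambda\,d\alpha. \tag{6.4}$$

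Pairing with $y'$ gives the terms of (6.1) that contain $y'$.

Next pair (6.4) with $\sum_jw'_j\gamma_j$, and apply (6.3) to $w'$. The result is

$$\sum_j\Big[(w_j'\gamma_j,y)+\int(w'_j\zeta_j,Sy)\,m_\lambda\,d\alpha\Big]-\sum_{i,j}\big(w'_j\,Xw_i,\Omega_{ji}\big)+\int(\Xi',HR)\,m_\lambda\,d\alpha,$$

where

$$\Omega_{ji}=P_0\int\zeta_j\,D^{-1}\zeta_i\,m_\lambda\,d\alpha.$$

The square bracket is $\simeq0$ by (6.2). The last integral is the remaining term of (6.1).

It remains to show that $\Omega_{ji}\simeq0$. We use $P_0\mathcal D=-XP_0$, the relations (6.2), and the identity $P_0(\zeta\,S\gamma)=P_0(\gamma\,S^*\zeta)$, which holds because $S$ commutes with uniform functions. They give

$$X\Omega_{ji}\simeq P_0\int\big(\zeta_j\,S\gamma_i-\zeta_i\,S\gamma_j\big)m_\lambda\,d\alpha\simeq P_0(-\gamma_i\gamma_j+\gamma_j\gamma_i)=0.$$

The function $\Omega_{ji}$ is odd, so it has zero mean, and (1.3) gives $\Omega_{ji}\simeq0$.

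Finally, in the errors coming from (6.3) for $w'$, the operator $\mathcal D^{-1}$ can be moved onto $R$ by duality. So no derivative of $w'$ or $y'$ appears in the bound for $\mathcal E$. ∎

**Lemma 5.** *If $\eta$ is small enough, then for each $z$ in the ball there is $\hat z$, with the same symmetries, such that*

$$\|\mathcal F(z)\|_r+\|\hat z\|_r\le C[z]_{r+\sigma}\qquad(0\le r\le100\sigma), \tag{6.5}$$

$$\|\hat z\|_0\le C\|\mathcal F(z)\|_\sigma,\qquad \|\mathcal F(z)+d\mathcal F(z)\hat z\|_0\le C\|\mathcal F(z)\|_\sigma^2. \tag{6.6}$$

*Proof.* Call a function *slow* if its Fourier support lies in $Z$. The speeds $c_i$ are distinct by (1.3), so for small $\delta_1$ the sets $\pm e_i+Z$ are disjoint. Every odd function in the range of $P$ then has a unique orthogonal decomposition

$$\sum_iw_i\cos\theta_i+y,\qquad y=\sum_i\beta_i\sin\theta_i+y^{\rm reg}.$$

Here the $w_i$ are slow and odd, the $\beta_i$ are slow and even, and $y^{\rm reg}$ has no modes in $\mathcal S$. Let $\mathcal Y$ be the space of such functions $y$. Since $\gamma_i-\cos\theta_i=O(\eta)$ uniformly, $J$ is an $L^2$ isomorphism from the pairs $(w,y)$ onto the odd functions in the range of $P$.

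We take as unknown $\mathsf x=(\xi,y,\hat\lambda)$. The $\xi_i$ are slow, even and of zero mean, and $y\in\mathcal Y$ satisfies $\langle\beta_i\rangle=0$. We set

$$\hat g=\tilde J\mathsf x:=J(X^{-1}\xi,y).$$

The test vectors are $\mathsf x'=(\xi',y')$, with $\xi'$ as above and $y'\in\mathcal Y$ arbitrary. Define an operator $\mathcal B$ by

$$(\mathsf x',\mathcal B\mathsf x)=(y',y)-\int\big(R(\xi',y'),HR(\xi,y)\big)m_\lambda\,d\alpha+\Big(\tilde J\mathsf x',\ \mathcal A_1\tilde J\mathsf x+\sum_j\hat\lambda_jY_j\Big). \tag{6.7}$$

We shall solve $\mathcal B\mathsf x=\tilde J^*\mathsf r$.

*The unperturbed operator.* A superscript $0$ denotes the value at $\varepsilon=0$, $z=z_0$. By (3.2) and Lemma 2(iii),

$$\zeta_i^0=-\frac{\sin\theta_i}{k_i(\alpha-c_i)}\quad\text{on }\mathcal K,\qquad Y_j^0=-b_jk_j^{-2}\sin\theta_j.$$

Hence $\mathcal B^0$ is block diagonal, with three kinds of blocks.

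1. On $y^{\rm reg}$ it is the multiplier $\Delta(\nu)$, which is bounded away from zero by Lemma 2(ii).

2. The unknown $\hat\lambda_j$ is paired with $\langle\beta'_j\rangle$, with coefficient $-b_j/(2k_j^2)\neq0$.

3. On the Fourier coefficients of $(\xi_i,\beta_i)$ at $\nu\in Z\setminus\{0\}$ it is the matrix

$$\frac12\begin{pmatrix}-k_i^{-4}\mathcal M_2&-k_i^{-3}\mathcal M_1\\-k_i^{-3}\mathcal M_1&1-k_i^{-2}\mathcal M_0\end{pmatrix},\qquad \mathcal M_j=\frac12\sum_\pm\int\frac{m\,d\alpha}{(\alpha-c_i)^j\,(\alpha-c_i\pm\boldsymbol\omega\cdot\nu/k_i)}.$$

Recall that $m$ vanishes near $c_i$. As $\boldsymbol\omega\cdot\nu\to0$, we have $\mathcal M_0\to k_i^2$ and $\mathcal M_1\to h'(c_i)$, while $\mathcal M_2$ stays bounded. The determinant therefore tends to $-h'(c_i)^2/(4k_i^6)\ne0$.

Fix $\delta_1$ so small that these matrices are uniformly invertible. Then $\mathcal B^0$ has a bounded inverse on every $H^r$.

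*The perturbation.* The operator $\mathcal B-\mathcal B^0$ is small. For the integral in (6.7) this follows from Lemma 3 with $K=R$ and $K^0=R^0$. The hypotheses hold by (5.6), and because $D^{-1}(\zeta_i-\zeta_i^0)$ and its $\alpha$-derivative act as multiplication by functions of size $O(\eta)$.

The last term of (6.7) contains $X^{-1}$, but only through the functions

$$\tilde J^*A_1,\qquad \tilde J^*A_2,\qquad \tilde J^*Y_j-\tilde J^{0*}Y_j^0.$$

These have $L^2$ norm $O(\eta)$ and $H^r$ norm at most $C[z]_{r+\sigma_1}$. So their contribution also satisfies (5.2).

For small $\eta$, the Neumann series for $\mathcal B^{-1}$ converges in $L^2$. It also converges in $H^r$, as one sees by using the equivalent norm $\|\cdot\|_r+[z]_{r+\sigma_1}\eta^{-1}\|\cdot\|_0$. By (5.2), the solution obeys

$$\|\mathsf x\|_r\le C\|\tilde J^*\mathsf r\|_r+C[z]_{r+\sigma_1}\|\tilde J^*\mathsf r\|_0.$$

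Define $w=X^{-1}\xi$, $\hat g=J(w,y)$, and define $\hat u$ by (5.4). After enlarging $\sigma_1$,

$$\|\hat z\|_r+\|(w,y)\|_r\le C\big(\|\mathcal F(z)\|_{r+\sigma_1}+[z]_{r+\sigma_1}\|\mathcal F(z)\|_{\sigma_1}\big).$$

Together with the tame bound $\|\mathcal F(z)\|_r\le C[z]_{r+\sigma_1}$, this gives (6.5). It also gives

$$\|\hat z\|_{\sigma_1}+\|(w,y)\|_{\sigma_1}\le C\|\mathcal F(z)\|_\sigma.$$

Finally take $\xi'=Xw'$ in (6.7). By Lemma 4 and the invertibility of $J$, equation (5.5) holds up to an $L^2$ error of size $C\|\mathcal F(z)\|_\sigma^2$. The term dropped from (5.3) satisfies the same bound. This proves (6.6). ∎

**Proof of Theorem 1.** We have $\|\mathcal F(z_0)\|_0\le C\varepsilon$. The iteration of Appendix A3, based on Lemma 5, produces a zero $z$ of $\mathcal F$ with $\|z-z_0\|_\sigma\to0$ as $\varepsilon\to0$.

Since $H^3(I)\subset C^2(I)$, Lemma 1 applies. Properties (i) and (ii) follow from Lemmas 1 and 2. Property (iii) follows from $\Phi=\varepsilon D^{-1}g$ and $D^{-1}g_0=\sum_ia_i\cos\theta_i$. ∎

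## 7. Concluding remarks

The proof does not depend on the sign of the interaction. For the attractive Poisson equation $\partial_x^2\phi=\rho-\bar\rho$, one prescribes $h(c_i)=-k_i^2$ in Section 4 and replaces $m$ by $-m$ in the field equation. Theorem 1 holds unchanged.

The gradient of $f$ is carried by the KAM curves of the particle motion, and $f$ is constant across every gap between them. This is why the chaotic orbits in the resonant zones never have to be analysed. It also means that our solutions are Hölder continuous but in general not $C^1$.

The profile depends on $\delta$ and on the waves, and the allowed amplitudes depend on the profile. We have not estimated this dependence. Nor do we prove that these states are stable, or that they attract the solutions seen in simulations. In higher dimensions KAM tori no longer separate phase space, so waves with non-parallel wave vectors would need a different argument.

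## Appendix A1. Earlier results

Travelling waves were introduced in [BGK], and small ones near an equilibrium were studied by Holloway and Dorning [HD]. Lin and Zeng [LZ] proved that they exist with any speed and period in every $W^{s,p}$ neighbourhood of an equilibrium, $s<1+1/p$. This is the closest earlier theorem. The local change of the profile in Appendix A2 follows their idea. For sufficiently regular perturbations of a stable equilibrium, Landau damping holds instead [MV].

Long-lived states made of counter-propagating waves appear in the simulations of Demeio and Zweifel [DZ] and of Manfredi [Ma]. The superposition principle was formulated by Buchanan and Dorning [BD1, BD2] and developed by Lancellotti and Dorning [LD]. These works are perturbative or numerical, and do not give exact solutions with more than one wave.

The description of $f$ by moving contours is the classical water-bag method [BR]. For a single water bag, where $f$ is the indicator function of a strip, Roulley [Ro] constructed quasi-periodic solutions by KAM reducibility, for most values of the strip width. Those solutions are discontinuous and lie near a flat strip. Theorem 1 concerns continuous solutions near an arbitrary equilibrium.

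The scale-by-scale control of the dressed propagator has an analogue in [GG], from which we take the structure of the cancellations. The substitution $\hat u=\ell\beta$ is from [SZ, LM]. Approximate inverses were introduced by Zehnder [Z]. The vanishing of $\Omega_{ji}$ is the usual isotropy of invariant tori, used in a similar way by Berti and Bolle [BB].

## Appendix A2. The profile on scale zero

Choose $I=[v_-,v_+]$ containing the $c_i$ and the support of $f_0$ in its interior, and so large that $|h[f_0']|\le1/8$ outside $I$. By the Borel–Cantelli lemma, almost every choice of the endpoints satisfies (b). Put

$$F^1=f_0+t\,(v-v_-)_+^2(v_+-v)_+^2,$$

with $t>0$ small. This function is smooth and positive inside $I$, and its derivative is Lipschitz on $\mathbb R$.

Let $\Theta$ be smooth and supported in $\{1\le|y|\le2\}$, with $\int\Theta'(y)\,dy/y=1$. For small $l>0$ set

$$F^2(v)=F^1(v)-\sum_i\chi\Big(\frac{v-c_i}l\Big)\big(F^1(v)-F^1(c_i)\big)+l\sum_i\beta_i\,\Theta\Big(\frac{v-c_i}l\Big).$$

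Then $F^2$ is constant near each $c_i$. Moreover

$$h[(F^2)'](c_i)=\beta_i+O(1)+O(l)|\beta|,$$

and this expression is affine in $\beta$. So there is a solution $\beta=O(1)$ of the $n$ equations $h[(F^2)'](c_i)=k_i^2$.

The difference $F^2-F^1$ is supported in intervals of length $4l$. It is $O(l)$, and its first two derivatives are $O(1)$ and $O(l^{-1})$. Its $W^{s,p}$ norm is therefore $O(l^{1+1/p-s})$, and it changes $h$ outside $I$ by $O(l)$. For small $t$ and $l$, properties (a) and (c) hold with room to spare.

The functions $1$, $(\alpha-c_i)^{-1}$ and $(\alpha-c_i)^{-2}$ are linearly independent on every interval. We can thus add to $(F^2)'$ an arbitrarily small smooth function, supported inside $I$ and away from the $c_i$, which leaves the integral and the values $h(c_i)$ unchanged and makes all $h'(c_i)$ non-zero. Call the result $m_0$. Property (d) holds for $\delta_0$ small enough.

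## Appendix A3. Convergence of the iteration

Let $\Pi_N$ be the projection on the modes $|\nu|\le N$. Choose $n_0$ so that $n_0^{-\sigma}=C\varepsilon\ge\|\mathcal F(z_0)\|_0$, and let $n_{j+1}=n_j^{3/2}$. Starting from $z_0$, define

$$z_{j+1}=z_j+\Pi_{n_j}\hat z_j,$$

where $\hat z_j$ is given by Lemma 5 at $z_j$. We prove by induction that, for small $\varepsilon$, the point $z_j$ lies in the ball and

$$\|\mathcal F(z_j)\|_0\le n_j^{-\sigma},\qquad [z_j]_{101\sigma}\le n_j^{3\sigma}.$$

This is true for $j=0$. If it is true for $j$, then (6.5) gives

$$\|\mathcal F(z_j)\|_{100\sigma}+\|\hat z_j\|_{100\sigma}\le Cn_j^{3\sigma}.$$

By interpolation and (6.6),

$$\|\mathcal F(z_j)\|_\sigma\le Cn_j^{-0.96\sigma},\qquad \|\hat z_j\|_\sigma\le Cn_j^{-0.92\sigma}.$$

The increments are summable, with a sum that tends to zero with $\varepsilon$. Hence $z_{j+1}$ stays in the ball. Next,

$$[z_{j+1}]_{101\sigma}\le Cn_j^{4\sigma}\le n_{j+1}^{3\sigma}.$$

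The first two derivatives of $\mathcal F$ are bounded on the ball, from $\|\cdot\|_\sigma$ to $\|\cdot\|_0$. Taylor's formula and (6.6) therefore give

$$\|\mathcal F(z_{j+1})\|_0\le C\big(\|\mathcal F(z_j)\|_\sigma^2+\|\hat z_j\|_\sigma^2+\|(1-\Pi_{n_j})\hat z_j\|_\sigma\big)\le C\big(n_j^{-1.84\sigma}+n_j^{-96\sigma}\big)\le n_{j+1}^{-\sigma}.$$

This closes the induction. The sequence converges in $\|\cdot\|_\sigma$ to a zero $z$ of $\mathcal F$, and $\|z-z_0\|_\sigma\le C\varepsilon^{0.92}$.
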